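\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{mathtools}
\usepackage{enumerate}
\usepackage{esint}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bW}{\boldsymbol{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\lip}{lip}

\begin{document}

\title{\Large\bf The exact range of uniqueness for the transport equation in $L^s_tL^p_x$}
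\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all $p,q,r,s\in[1,\infty]$ for which weak solutions $\rho\in L^s_tL^p_x$ of the transport equation on $\T^d$, $d\ge2$, are unique for every divergence-free field $\bu\in L^r_tW^{1,q}_x\cap L^{s'}_tL^{p'}_x$. This is the case if and only if $\frac1q+\frac{d-1}{dp}\le1$, $(p,q)\ne(1,d)$ and $\frac1{sq}\le\frac1{r'}(\frac1{d-1}+\frac1{p'})$. For nonnegative solutions the last condition is replaced by $\frac1s(\frac1q-\frac1d)\le\frac1{r'p'}$. The first statement closes the gap between the counterexamples of Wu--Zhang and Wu and the uniqueness theorem of Huysmans. We also prove a conjecture of Huysmans on non-uniqueness in $C_tL^1_x$ for fields in $C_tW^{1,d}_x$.

\noindent{\bf MR Subject Classification:} 35A02; 35D30; 35Q49.
\end{abstract}

\section{Introduction}

Let $d\ge2$ and let $\bu\in L^1(0,1;W^{1,1}(\T^d;\R^d))$ be divergence-free. We study the Cauchy problem
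\begin{equation}\label{TE}
\partial_t\rho+\bu\cdot\nabla\rho=0,\qquad\rho|_{t=0}=\rho_0\in L^1(\T^d).
\end{equation}
A weak solution is a function $\rho\in L^1_{t,x}$ such that $\rho\bu\in L^1_{t,x}$ and
\[
\int_{\T^d}\rho_0\phi(0,x)\,dx+\int_0^1\int_{\T^d}\rho(\partial_t\phi+\bu\cdot\nabla\phi)\,dx\,dt=0\quad\text{for all }\phi\in C_c^\infty([0,1)\times\T^d).
\]
By \cite{DL89}, $\bu$ has a flow $X_t$ with $X_0=\mathrm{id}$: for a.e.\ $x$ the map $t\mapsto X_t(x)$ is an absolutely continuous integral curve of $\bu$, and each $X_t$ preserves Lebesgue measure and is invertible up to null sets. We call $\rho$ \emph{Lagrangian} if $\rho(t,X_t(x))=\rho_0(x)$ for a.e.\ $(t,x)$. Each datum has at most one Lagrangian solution.

Our question is for which exponents the assumptions $\rho\in L^s_tL^p_x$ and $\bu\in L^r_tW^{1,q}_x$ force uniqueness. Throughout the paper,
\[
\alpha:=1-\frac1d .
\]

\subsection{Background}

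The commutator argument of DiPerna and Lions \cite{DL89} gives uniqueness when $\frac1p+\frac1q\le1$ and $\frac1s+\frac1r\le1$. For bounded densities it was extended to $BV$ fields by Ambrosio \cite{Amb04}. Counterexamples with divergence-free Sobolev fields began with \cite{MS18}. The ones relevant here have the following ranges.
\begin{enumerate}[(I).]
\item \cite{MS18,MS20} (Modena and Sz\'ekelyhidi, Modena and Sattig): $r=s=\infty$ and $\frac1p+\frac1q>1+\frac1d$.
\item \cite{BCK} (Bru\`e, Colombo and Kumar): $r=s=\infty$ and $\frac1q+\frac\alpha p>1$, with nonnegative densities.
\item \cite{CL21,CL22} (Cheskidov and Luo): $r=s=1$, $p>1$ and $\frac1p+\frac1q>1$; later $r=1$ and all $s,q<\infty$.
\item \cite{WZ23} (Wu and Zhang): $d\ge3$, $p,q,s<\infty$, $p>1$, and
\[
\frac1p+\frac1q>1-\frac{p-1}{4p(p+1)},\qquad\frac s{r'}\le\frac{2\beta_0}{1+4\beta_0},\qquad\text{where }\beta_0=\frac{(p-1)(d-1)}{4p(p+1)}.
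\]
\item \cite{Wu23} (Wu): $p,q,s<\infty$, $r<s'$ and $\frac1p+\frac{r'}{sq}>1+\frac1{d-1}$.
\end{enumerate}

On the uniqueness side, nonnegative solutions were treated by Caravenna and Crippa \cite{CC21} for $q>d$, and by Bru\`e, Colombo and De Lellis \cite{BCD21} for $s=\infty$ and $\frac1q+\frac\alpha p<1$. Colombo and Sorella \cite{CS26} recently proved uniqueness of signed solutions for $s=\infty$, $r=1$ under the condition
\begin{equation}\label{A}
\frac1q+\frac\alpha p\le1,\qquad(p,q)\ne(1,d).\tag{A}
\end{equation}
Independently, Huysmans \cite{Huy26} proved it under \eqref{A} and $\frac1r+\frac\alpha s\le1$. He also observed that (V) makes this time condition sharp when $\frac1q+\frac\alpha p=1$.

When the inequality in \eqref{A} is strict, there is a region of exponents between the range of \cite{Huy26} and the range (V). The problem of finding the optimal relation among the four exponents is posed in \cite[Section 1]{Wu23}. For nonnegative solutions with $s<\infty$ the undecided region is larger, since (III)--(V) concern signed densities.

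\subsection{Main results}

We settle both problems, including all endpoints.

\begin{theorem}\label{thm-signed}
Let $d\ge2$ and $p,q,r,s\in[1,\infty]$, and consider the condition
\begin{equation}\label{B}
\frac1{sq}\le\frac1{r'}\Big(\frac1{d-1}+\frac1{p'}\Big).\tag{B}
\end{equation}
\begin{enumerate}[(i).]
\item If \eqref{A} and \eqref{B} hold and $\bu\in L^r_tW^{1,q}_x$ is divergence-free, then every weak solution $\rho\in L^s_tL^p_x$ is Lagrangian, and hence unique.
\item Otherwise there is a divergence-free $\bu\in L^r_tW^{1,q}_x\cap L^{s'}_tL^{p'}_x$ for which \eqref{TE} has two solutions in $L^s_tL^p_x$ with the same datum.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-positive}
Let $d\ge2$ and $p,q,r,s\in[1,\infty]$, and consider the condition
\begin{equation}\label{C}
\frac1s\Big(\frac1q-\frac1d\Big)\le\frac1{r'p'}.\tag{C}
\end{equation}
\begin{enumerate}[(i).]
\item If \eqref{A} and \eqref{C} hold and $\bu\in L^r_tW^{1,q}_x\cap L^{s'}_tL^{p'}_x$ is divergence-free, then every nonnegative weak solution $\rho\in L^s_tL^p_x$ is Lagrangian.
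\item Otherwise there is a divergence-free $\bu\in L^r_tW^{1,q}_x\cap L^{s'}_tL^{p'}_x$ for which \eqref{TE} has two nonnegative solutions in $L^s_tL^p_x$ with the same datum.
\item The assumption $\bu\in L^{s'}_tL^{p'}_x$ can be removed from (i) if and only if we are not in the case $q=d$, $r=1$, $s<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
The hypotheses in (IV) imply $\frac1q>\frac7{8p'}$ and $\frac s{r'}(\frac1{d-1}+\frac1{p'})\le\frac3{4p'}$, so they lie strictly inside the region where \eqref{B} fails. Theorem~\ref{thm-signed} thus replaces the range of the main theorem of \cite{WZ23} by the optimal one, in the same class of fields. Part (i) is the main new point: it goes beyond \cite{Huy26} whenever $\frac1r+\frac\alpha s>1$. Most of part (ii) is due to \cite{BCK,CL22,Wu23}. We add the endpoints $p=\infty$ and $(p,q)=(1,d)$, and give a short proof of (V). In Theorem~\ref{thm-positive}, both the uniqueness and the counterexamples on the two sides of \eqref{C} are new for $s<\infty$ and $q\le d$, outside the ranges of \cite{Huy26} and (II).
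\end{remark}

Taking $s=p=1$ gives the following.

\begin{corollary}
Weak solutions in $L^1_{t,x}$ are unique for all divergence-free $\bu\in L^r_tW^{1,q}_x$ if and only if $q>d$ and $\frac1r+\frac{d-1}q\le1$.
\end{corollary}

For comparison, \cite{Huy26} requires $r\ge d$ in this class. The two theorems follow from (II) and the next three results. In the first one, $M$ is the maximal operator in space.

\begin{theorem}\label{thm-crit}
Let $\bu\in L^1_tW^{1,1}_x$ be divergence-free, let $F=|\nabla\bu|$, and let $\rho$ be a weak solution. Then $\rho$ is Lagrangian in each of the following cases.
\begin{enumerate}[(i).]
\item For some measurable $\Lambda\colon[0,1]\to[0,\infty]$,
\[
\int_0^1\Big(\Lambda(t)+\int_{\{F(t)>\Lambda(t)\}}(M\rho)^\alpha F\,dx\Big)dt<\infty.
\]
\item $\rho\ge0$ and, for some measurable $\Lambda\colon[0,1]\to[0,\infty]$,
\[
\int_0^1\Big(\int_0^{\Lambda(t)}|\{F(t)>a\}|^{1/d}\,da+\int_{\{F(t)>\Lambda(t)\}}(M\rho)^\alpha F\,dx\Big)dt<\infty.
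\]
\item $\rho\ge0$, $\rho\in L^s_tL^p_x$ and $\bu\in L^1_tW^{1,d}_x\cap L^{s'}_tL^{p'}_x$ for some $s\in[1,\infty]$ and $p\in(1,\infty]$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-flex}
Let $s<\infty$ and assume one of the following:
\begin{center}
{\rm(a)} \eqref{B} fails;\qquad{\rm(b)} $p>1$ and \eqref{C} fails;\qquad{\rm(c)} $p>1$, $q=d$ and $r=1$.
\end{center}
Let $\varepsilon>0$ and let $\tilde\rho\in C([0,1]\times\T^d)$ have spatial mean independent of $t$. Then there are a divergence-free $\bu$ and a weak solution $\rho$ with datum $\tilde\rho(0)$ such that
\[
\|\bu\|_{L^r_tW^{1,q}_x}\le\varepsilon,\qquad\|\rho-\tilde\rho\|_{L^s_tL^p_x}\le\varepsilon.
\]
In cases {\rm(a)} and {\rm(b)}, $\bu\in L^{s'}_tL^{p'}_x$. In cases {\rm(b)} and {\rm(c)}, $\rho\ge0$ if $\tilde\rho\ge0$.
\end{theorem}

\begin{theorem}\label{thm-W1d}
There are a divergence-free $\bu\in C_tW^{1,d}_x\cap C_{t,x}$ and a nonnegative weak solution $\rho\in C_tL^1_x$ such that $\rho(t)\equiv1$ for $t\notin(\frac13,\frac23)$ and $\rho(\frac12)\not\equiv1$.
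\end{theorem}

\begin{remark}
After rescaling time, $\rho-1$ is the solution predicted in \cite[Conjecture 1.4]{Huy26}. A version of this example that is only bounded in time is stated without proof in \cite[Remark 1.2]{CS26}.
\end{remark}

\begin{remark}
Theorem~\ref{thm-crit}(i) with $\Lambda=0$ and $\rho_0=0$ is \cite[Theorem 1.3]{Huy26}. We use two ideas of that paper: averaging $\bu$ at a scale fixed by the mass of $\rho$, and building the test function from transported spheres. We combine them with a weighted form of Lipschitz truncation \cite{AF84}, at a level that depends on the trajectory. As a result, the part of $\nabla\bu$ below $\Lambda(t)$ is never multiplied by $\rho$. Parts (ii) and (iii) start from the superposition principle, as in \cite{CC21,BCD21}, and (iii) uses a splitting of scales of Brezis--Wainger type \cite{BW80}. Our counterexamples gather mass into small balls, move the balls, and spread the mass again, in the spirit of \cite{Kum24,BCK}. Concentrating the motion in time is the idea of \cite{CL21}.
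\end{remark}

\begin{proof}[Proof of Theorems~\ref{thm-signed} and~\ref{thm-positive}]
\emph{Uniqueness.} Assume \eqref{A}. If $q=\infty$, apply Theorem~\ref{thm-crit}(i) with $\Lambda=\|F(t)\|_{L^\infty}$. Let $q<\infty$ and define $\bar q\in[1,d]$ by
\begin{equation}\label{qbar}
\frac1{\bar q}=1-\frac\alpha p=\frac1d+\frac\alpha{p'}.
\end{equation}
Then \eqref{A} says that $q\ge\bar q$, with strict inequality if $p=1$, and \eqref{B} says that $\frac\alpha s\le\frac q{\bar qr'}$. Put $H(t)=1+\|F(t)\|_{L^q}^r+\|\rho(t)\|_{L^p}^s$, omitting a term if its exponent is infinite. Then $H\in L^1_t$, and $\|F\|_{L^q}\lesssim H^{1/r}$, $\|\rho\|_{L^p}\lesssim H^{1/s}$ with constants depending on $\rho,\bu$. For $\Lambda=H^\beta$, Lemma~\ref{lem-tail} below gives
\begin{equation}\label{Hpower}
\int_{\{F>\Lambda\}}(M\rho)^\alpha F\,dx\lesssim H^{\frac\alpha s+\frac q{\bar qr}+\beta(1-\frac q{\bar q})}.
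\end{equation}
For $\beta=1$ the exponent is $1+\frac\alpha s-\frac q{\bar qr'}$, which is at most $1$ under \eqref{B}. So Theorem~\ref{thm-crit}(i) proves Theorem~\ref{thm-signed}(i).

Now let $\rho\ge0$ and assume \eqref{C}. We use $|\{F>a\}|\le\min\{1,(\|F\|_{L^q}/a)^q\}$. If $q>d$, Theorem~\ref{thm-crit}(ii) applies with $\Lambda=\infty$. If $q<d$, take $\beta=\frac1r+\frac1{r'}(1-\frac qd)^{-1}$. Then
\[
\int_0^\Lambda|\{F>a\}|^{1/d}\,da\lesssim\|F\|_{L^q}^{q/d}\Lambda^{1-q/d}\lesssim H,
\]
and the exponent in \eqref{Hpower} equals $1+\frac\alpha s-\frac\alpha{r'p'}(\frac1q-\frac1d)^{-1}\le1$. So Theorem~\ref{thm-crit}(ii) applies again. If $q=d$, then $p>1$. For $r>1$ we lower $q$ slightly, keeping \eqref{A} and \eqref{C}. For $r=1$ we use Theorem~\ref{thm-crit}(iii). Only this last case needs $\bu\in L^{s'}_tL^{p'}_x$, and for $s=\infty$ that follows from the Sobolev embedding.

\emph{Non-uniqueness.} If $\frac1q+\frac\alpha p>1$, then $p,q<\infty$. By \cite[Theorem 1.1]{BCK} there is a compactly supported divergence-free field in $C([0,1];W^{1,q}\cap L^{p'}(\R^d))$ with two nonnegative solutions in $C([0,1];L^p(\R^d))$ having the same datum. Both are constant in time outside the support of the field, so rescaling that support into $(0,1)^d$ gives an example on $\T^d$. If $(p,q)=(1,d)$, compare the solution of Theorem~\ref{thm-W1d} with the constant $1$.

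If \eqref{A} holds and \eqref{B} or \eqref{C} fails, then $s<\infty$. If \eqref{C} fails we also have $q<d$, and hence $p>1$. Apply case (a) or (b) of Theorem~\ref{thm-flex} with $\tilde\rho=1+t\cos2\pi x_1$ and $\varepsilon$ small. The resulting solution has datum $1$ and differs from the constant $1$. Case (c) completes Theorem~\ref{thm-positive}(iii) in the same way.
\end{proof}

\subsection{Notations}

Primes denote H\"older conjugates, and $1/\infty=0$. Functions on $\T^d$ are identified with periodic functions on $\R^d$. We write
\[
Mf(y)=\sup_{a>0}\fint_{B(y,a)}|f|,\qquad I_af(y)=\int_{B(y,a)}\frac{f(y')}{|y-y'|^{d-1}}\,dy',\qquad\bu_a(y)=\fint_{B(y,a)}\bu,
\]
and $\lip f(y)=\limsup_{y'\to y}|f(y')-f(y)|/|y'-y|$. Unless stated otherwise, the constants in $\lesssim$ and the constants $C$ depend only on $d$ and the exponents.

For $f$ of zero mean, $\|f\|_*$ is the supremum of $\int_{\T^d}f\phi$ over $1$-Lipschitz $\phi$. For $\sigma\in\mathbb N$, $\cQ_\sigma$ is the partition of $[0,1)^d$ into cubes of side $1/\sigma$. We call $f$ \emph{$\sigma$-balanced} if its integral over each of these cubes is zero. In that case $\|f\|_*\le\sqrt d\,\sigma^{-1}\|f\|_{L^1}$.

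\section{Main Propositions and the Proofs of Theorems~\ref{thm-flex} and~\ref{thm-W1d}}

Our iteration keeps the defect concentrated at finitely many times. An \emph{approximate solution} consists of a divergence-free $\bu\in C_c^\infty((0,1)\times\T^d)$, a bounded $\rho$ with spatial mean independent of $t$, and a finite set $J\subset(0,1)$, with two properties:
\begin{itemize}
\item $\bu$ vanishes for all times near $J$;
\item on each component of $[0,1]\setminus J$, $\rho$ is continuous into $L^1$ and solves the transport equation.
\end{itemize}
Thus $\rho$ is constant in time just before and just after each $t\in J$, and we take it right-continuous. We call $\rho(t+)-\rho(t-)$ a \emph{jump}, and we define the \emph{defect}
\[
\cE(\rho):=\sum_{t\in J}\|\rho(t+)-\rho(t-)\|_*.
\]
For every $\phi\in C_c^\infty([0,1)\times\T^d)$,
\begin{equation}\label{defect}
\Big|\int\rho(0)\phi(0)\,dx+\iint\rho(\partial_t\phi+\bu\cdot\nabla\phi)\,dx\,dt\Big|\le\cE(\rho)\|\nabla\phi\|_{L^\infty}.
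\end{equation}

\begin{proposition}\label{prop1}
Let the exponents be as in Theorem~\ref{thm-flex}. There is a constant $C_0$ with the following property. Let $(\rho,\bu)$ be an approximate solution with $\cE(\rho)<E$, and let $\nu,\delta>0$. Then there is an approximate solution $(\rho^1,\bu^1)$ with $\rho^1(0)=\rho(0)$ and
\[
\cE(\rho^1)<\delta,\qquad\|\bu^1-\bu\|_{L^r_tW^{1,q}_x}\le\delta,\qquad\|\rho^1-\rho\|_{L^s_tL^p_x}\le C_0\nu,\qquad\|\rho^1\bu^1-\rho\bu\|_{L^1_{t,x}}\le E.
\]
In cases {\rm(a)} and {\rm(b)}, $\|\bu^1-\bu\|_{L^{s'}_tL^{p'}_x}\le C_0E/\nu$. In cases {\rm(b)} and {\rm(c)}, $\rho^1\ge0$ if $\rho\ge0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-flex}]
Let $\bu^0=0$ and $\rho^0(t)=\tilde\rho(\lfloor Nt\rfloor/N)$ for $t<1$, extended by continuity at $t=1$. Take $N$ so large that $\|\rho^0-\tilde\rho\|_{L^s_tL^p_x}\le\varepsilon/2$. Fix $E_0>\cE(\rho^0)$ and put $E_n=4^{-n}E_0$. We obtain $(\rho^{n+1},\bu^{n+1})$ from $(\rho^n,\bu^n)$ by Proposition~\ref{prop1} with
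\[
E=E_n,\qquad\nu=2^{-n-2}\varepsilon/C_0,\qquad\delta=\min\{2^{-n-1}\varepsilon,E_{n+1}\}.
\]
Then $\rho^n\to\rho$ in $L^s_tL^p_x$ and $\bu^n\to\bu$ in $L^r_tW^{1,q}_x$, with the required bounds. In cases (a) and (b), $\bu^n$ also converges in $L^{s'}_tL^{p'}_x$. The products $\rho^n\bu^n$ converge in $L^1_{t,x}$, and passing to an a.e.\ convergent subsequence identifies the limit as $\rho\bu$. By \eqref{defect}, $\rho$ is a weak solution.
\end{proof}

We say that a nonnegative approximate solution has \emph{type} $(\sigma,\tau,\beta)$ if every jump is $\sigma$-balanced and has $L^1$ norm at most $\beta$, and if the \emph{windows} $(t-\tau,t+\tau)$, $t\in J$, are disjoint subsets of $(0,1)$ on which $\bu$ vanishes.

\begin{proposition}\label{prop2}
Let $(\rho,\bu)$ have type $(\sigma,\tau,\beta)$. Then there is $(\rho^1,\bu^1)$ of type $(24\sigma,\tau/12,\beta/2)$, with at most eight times as many jumps, such that
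\[
\sup_t\|\rho^1(t)-\rho(t)\|_{L^1}\le2\beta,\qquad\|\bu^1-\bu\|_{L^\infty_{t,x}}+\|\bu^1-\bu\|_{L^\infty_tW^{1,d}_x}\lesssim\frac1{\sigma\tau}.
\]
The new windows lie inside the old ones, and $(\rho^1,\bu^1)=(\rho,\bu)$ outside the old windows.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-W1d}]
Let $\bu^0=0$. Let $\rho^0(t)=2\cdot\one_{\{0\le x_1<1/2\}}$ for $t\in[\frac5{12},\frac7{12})$, and $\rho^0(t)=1$ otherwise. This pair has type $(1,\frac1{12},1)$. Iterating Proposition~\ref{prop2} gives pairs $(\rho^n,\bu^n)$ of type $(24^n,12^{-n-1},2^{-n})$ with at most $2\cdot8^n$ jumps. Hence $\cE(\rho^n)\lesssim6^{-n}$.

The increments of $\bu^n$ are $O(2^{-n})$ in $C_{t,x}\cap C_tW^{1,d}_x$. The increments of $\rho^n$ are $O(2^{-n})$ in $L^1_x$, uniformly in $t$. The limit $\rho$ is continuous into $L^1$, because the jumps tend to zero uniformly. It is a weak solution by \eqref{defect}. Nothing is changed at times outside $(\frac13,\frac12)\cup(\frac12,\frac23)$.
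\end{proof}

\section{Technical tools}

\subsection{Averages and maximal functions}

Let $\bu\in W^{1,1}_{\rm loc}(\R^d)$ and $F=|\nabla\bu|$. The average $\bu_a(y)$ is $C^1$ in $(y,a)$ for $a>0$, and
\begin{equation}\label{avg}
|\nabla_y\bu_a(y)|,\ |\partial_a\bu_a(y)|\le\fint_{B(y,a)}F.
\end{equation}
Integrating \eqref{avg} gives, for $0<a\le b$,
\begin{equation}\label{twoscale}
|\bu_a(y)-\bu_b(y)|\lesssim\int_{B(y,b)}\max\{a,|y-y'|\}^{1-d}F(y')\,dy'.
\end{equation}
It also gives, at every Lebesgue point $y$ of $\bu$,
\begin{equation}\label{potential}
|\bu(y)-\bu_a(y)|\lesssim I_aF(y),\qquad|\bu(y)-\bu_a(y')|\lesssim I_{3a}F(y)\quad\text{if }|y-y'|\le2a.
\end{equation}
For $f\ge0$ we have the standard bounds \cite{Hed72}
\begin{equation}\label{hedberg}
I_af(y)\lesssim aMf(y),\qquad I_af(y)\lesssim\|f\|_{L^1(B(y,a))}^{1/d}(Mf(y))^\alpha.
\end{equation}

If $Mf$ is finite a.e., then $\omega=(Mf)^\alpha$ satisfies $M\omega\lesssim\omega$ a.e.\ \cite{CR80}. The Fefferman--Stein inequality $\lambda\int_{\{MG>\lambda\}}\omega\lesssim\int|G|M\omega$ of \cite{FS71} therefore yields
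\begin{equation}\label{weighted}
\lambda\int_{\{MG>\lambda\}}\omega\,dy\lesssim\int_{\R^d}|G|\,\omega\,dy\qquad(\lambda>0).
\end{equation}

\begin{lemma}\label{lem-tail}
Assume \eqref{A} and $q<\infty$, and let $\bar q$ be given by \eqref{qbar}. For functions $\rho$ and $F\ge0$ on $\T^d$ and $\Lambda>0$,
\[
\int_{\{F>\Lambda\}}(M\rho)^\alpha F\,dx\lesssim\|\rho\|_{L^p}^\alpha\|F\|_{L^q}^{q/\bar q}\Lambda^{1-q/\bar q}.
\]
\end{lemma}
\begin{proof}
If $p>1$, use H\"older's inequality with exponents $p/\alpha$ and $\bar q$, the boundedness of $M$ on $L^p$, and $\int_{\{F>\Lambda\}}F^{\bar q}\le\Lambda^{\bar q-q}\|F\|_{L^q}^q$. If $p=1$, then $\bar q=d<q$. The weak $(1,1)$ bound gives $\int_A(M\rho)^\alpha\lesssim\|\rho\|_{L^1}^\alpha|A|^{1/d}$. Apply this to the sets $\{2^j\Lambda<F\le2^{j+1}\Lambda\}$, which have measure at most $(2^{-j}\|F\|_{L^q}/\Lambda)^q$, and sum over $j\ge0$.
\end{proof}

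\subsection{Moving balls}

\begin{lemma}\label{lem-W}
For $\xi\in\R^d$ and $L\in\mathbb N$ there is a divergence-free $\bW_{\xi,L}\in C_c^\infty(B(0,2^L))$, equal to $\xi$ on $B(0,1)$, such that
\[
|\bW_{\xi,L}|+|\nabla\bW_{\xi,L}|\lesssim|\xi|,\qquad\|\nabla\bW_{\xi,L}\|_{L^d}\lesssim|\xi|L^{-\alpha}.
\]
\end{lemma}
\begin{proof}
Take $\chi\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$, and put $V_i=\frac1{d-1}\sum_j\partial_j[\chi(\xi_ix_j-\xi_jx_i)]$. The field $V$ is divergence-free and equals $\xi$ on $B(0,1)$. Set $\bW_{\xi,L}(x)=\frac1L\sum_{j=0}^{L-1}V(2^{-j}x)$. The gradients of the terms have disjoint supports and equal $L^d$ norms.
\end{proof}

Let $\phi_\epsilon=|B(0,\epsilon)|^{-1}\one_{B(0,\epsilon)}$. For any smooth function $\vartheta(t)$, the density $\phi_\epsilon(x-z-\vartheta\xi)$ solves the transport equation with the field $\dot\vartheta\,\bW_{\xi,L}((x-z-\vartheta\xi)/\epsilon)$.

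\subsection{Emptying a small set}

Given $\sigma\in\mathbb N$, a bounded $h$, and a set $U\subset\T^d$ with $|U|\le\sigma^{-d}/2$, define
\[
h^U:=h\one_{\T^d\setminus U}+\sum_{Q\in\cQ_\sigma}\frac{\int_{Q\cap U}h}{|Q\setminus U|}\one_{Q\setminus U}.
\]
Then $h^U$ vanishes on $U$, it is nonnegative if $h$ is, and $h^U-h$ is $\sigma$-balanced. Moreover
\begin{equation}\label{empty}
\|h^U\|_{L^\infty}\le2\|h\|_{L^\infty},\qquad\|h^U-h\|_{L^1}\le2|U|\|h\|_{L^\infty}.
\end{equation}

\section{Proofs of Propositions~\ref{prop1} and~\ref{prop2}}

We replace each jump by exact motions of balls, carried out while the old field vanishes. The new jumps gather mass into the balls and release it. Sections~\ref{sec-split}--\ref{sec-conclusion} prove Proposition~\ref{prop1}. We may assume that $J\ne\emptyset$ and that no jump is zero.

\subsection{Splitting the jumps}\label{sec-split}

Let $t_0\in J$, $f=\rho(t_0-)$ and $g=\rho(t_0+)$. By Kantorovich--Rubinstein duality there is a measure $\pi\ge0$ on $\T^d\times\T^d$ with marginals $(f-g)_+$ and $(g-f)_+$ such that $\int\operatorname{dist}(x,y)\,d\pi=\|g-f\|_*$.

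Fix $\sigma\in\mathbb N$. Enumerate the pairs $(Q_k,Q_k')$ of cubes in $\cQ_\sigma$ with $m_k:=\pi(Q_k\times Q_k')>0$, and let $f_k,g_k$ be the marginals of $\pi$ restricted to $Q_k\times Q_k'$. Put
\[
h_k:=\min\{f,g\}+\sum_{j<k}g_j+\sum_{j>k}f_j.
\]
Then $\min\{f,g\}\le h_k\le\max\{f,g\}$ and $h_k+g_k=h_{k+1}+f_{k+1}$. The successive moves $h_k+f_k\to h_k+g_k$ lead from $f$ to $g$.

Choose distinct points $x_k,y_k$ in the interiors of $Q_k,Q_k'$. Let $\xi_k$ be a shortest vector from $x_k$ to $y_k$ in $\T^d$, and let $\ell_k=|\xi_k|$. From now on $k$ runs over the moves of all the jumps. The total mass $\mathfrak m=\sum_km_k$ does not depend on $\sigma$, and
\begin{equation}\label{cost}
c:=\sum_km_k\ell_k\le\cE(\rho)+2\sqrt d\,\mathfrak m/\sigma.
\end{equation}

\subsection{Constructing perturbations}

Let $K\ge4$ and $L,\mu\in\mathbb N$. We take $n=\mu$ in case (a) and $n=1$ in cases (b), (c). We take $L=1$ in cases (a), (b). Define
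\[
\epsilon_k=\frac{\ell_k}{K\mu},\qquad P_k=m_k\epsilon_k^{-d}(n\epsilon_k^d)^{1/p},\qquad T_k=\Big(\frac\nu{P_k}\Big)^s\frac{m_k\ell_k}c.
\]
As $\mu\to\infty$, $P_k$ is a constant multiple of $\mu^{d-(d-1)/p}$ in case (a), and of $\mu^{d/p'}$ in cases (b), (c). So $T_k\to0$ in every case.

Choose disjoint open intervals around the points of $J$, with closures in $(0,1)$, on which $\bu=0$. Take their total length $\eta$ so small that $3\eta^{1/s}\|\rho\|_{L^\infty}\le\nu$. For large $\mu$, the interval around $t_0$ contains disjoint closed intervals $\mathcal I_k$ of lengths $T_k$, one for each move of that jump, in increasing order. Let $\vartheta_k$ increase smoothly from $0$ to $1$ on $\mathcal I_k$, be constant near the endpoints, and satisfy $\dot\vartheta_k\le2/T_k$.

Let $e_k$ be a unit vector orthogonal to $\xi_k$, and write $z_k(\theta)=x_k+\theta\xi_k/n$. For $t\in\mathcal I_k$ set
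\begin{align*}
\Theta_k&:=m_k\sum_{i=0}^{n-1}\phi_{\epsilon_k}\big(x-z_k(i+\vartheta_k)\big)-m_k\sum_{i=1}^{n-1}\phi_{\epsilon_k}\big(x-z_k(i)-3\epsilon_ke_k\big),\\
\bw_k&:=\dot\vartheta_k\sum_{i=0}^{n-1}\bW_{\xi_k/n,L}\Big(\frac{x-z_k(i+\vartheta_k)}{\epsilon_k}\Big),
\end{align*}
and let both vanish at other times. Thus $n$ positive balls each advance by one place along the segment, while $n-1$ negative balls rest beside it.

Let $U_k$ be the $2^L\epsilon_k$-neighbourhood of the segment. Then $|U_k|\to0$ as $\mu\to\infty$, and for large $\mu$ there is no overlap caused by periodization. The terms of $\bw_k$ are supported in $U_k$, and their supports are disjoint because $K\ge4$. The negative balls do not meet $U_k$. Therefore $h_k^{U_k}+\Theta_k$ solves the transport equation with the field $\bw_k$ on $\mathcal I_k$.

Define $\bu^1=\bu+\sum_k\bw_k$. In the interval around $t_0$, let $\rho^1$ equal $f$ before the first $\mathcal I_k$, equal $h_k^{U_k}+\Theta_k$ on $\mathcal I_k$, and equal $h_k+g_k$ from the end of $\mathcal I_k$ until the next move. At all other times let $\rho^1=\rho$. This is an approximate solution whose jumps are at the endpoints of the $\mathcal I_k$. If $n=1$ and $\rho\ge0$, then $\rho^1\ge0$.

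\subsection{Estimates on the perturbations}

\begin{lemma}\label{lem-pert}
For large $\mu$,
\[
\|\rho^1-\rho\|_{L^s_tL^p_x}\lesssim\nu,\qquad\|\rho^1\bu^1-\rho\bu\|_{L^1_{t,x}}=c.
\]
In cases {\rm(a)} and {\rm(b)}, $\|\bu^1-\bu\|_{L^{s'}_tL^{p'}_x}\lesssim c/\nu$.
\end{lemma}
\begin{proof}
We have $\|\Theta_k(t)\|_{L^p}\lesssim P_k$ and $\sum_kT_kP_k^s=\nu^s$. By \eqref{empty}, the rest of $\rho^1-\rho$ is bounded by $3\|\rho\|_{L^\infty}$, and it is supported on a set of times of measure at most $\eta$. This proves the first bound.

The difference of the fluxes is $\sum_k\Theta_k\bw_k$. In the $k$th move, $n$ balls of mass $m_k$ each travel the distance $\ell_k/n$. This gives the second statement.

If $L=1$, then $|\bw_k|\lesssim\ell_k/(nT_k)$, and $\bw_k(t)$ is supported in a set of measure $\lesssim n\epsilon_k^d$. Hence
\[
\|\bw_k\|_{L^{s'}_tL^{p'}_x}\lesssim T_k^{-1/s}\frac{\ell_k}n(n\epsilon_k^d)^{1/p'}=\frac{m_k\ell_k}{T_k^{1/s}P_k}=\frac c\nu\Big(\frac{m_k\ell_k}c\Big)^{1/s'}.
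\]
The $\bw_k$ have disjoint supports in time, so the last bound follows.
\end{proof}

\begin{lemma}\label{lem-sob}
As $\mu\to\infty$, the norm $\|\bw_k\|_{L^r_tW^{1,q}_x}$ tends to zero in cases {\rm(a)} and {\rm(b)}. In case {\rm(c)} it is at most $C\ell_kL^{-\alpha}+o(1)$.
\end{lemma}
\begin{proof}
For $L=1$,
\[
\|\bw_k\|_{L^r_tW^{1,q}_x}\lesssim T_k^{-1/r'}\frac{\ell_k}{n\epsilon_k}(n\epsilon_k^d)^{1/q}.
\]
The right side is a constant multiple of $\mu^\gamma$, where
\[
\gamma=(d-1)\Big[\frac s{r'}\Big(\frac1{d-1}+\frac1{p'}\Big)-\frac1q\Big]\ \text{ in case (a)},\qquad\gamma=d\Big[\frac s{r'p'}-\frac1q+\frac1d\Big]\ \text{ in case (b)}.
\]
These numbers are negative because \eqref{B} and \eqref{C}, respectively, fail. In case (c), Lemma~\ref{lem-W} and the scale invariance of $\|\nabla\cdot\|_{L^d}$ give $\|\nabla\bw_k\|_{L^1_tL^d_x}\lesssim\ell_kL^{-\alpha}$. Also $\|\bw_k\|_{L^1_tL^d_x}\lesssim\ell_k2^L\epsilon_k\to0$.
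\end{proof}

\subsection{Estimate on the new defect and conclusion}\label{sec-conclusion}

The jump at the start of $\mathcal I_k$ is
\[
(h_k^{U_k}-h_k)+\big(m_k\phi_{\epsilon_k}(\cdot-x_k)-f_k\big)+m_k\sum_{i=1}^{n-1}\big[\phi_{\epsilon_k}(\cdot-z_k(i))-\phi_{\epsilon_k}(\cdot-z_k(i)-3\epsilon_ke_k)\big].
\]
The first term tends to zero in $\|\cdot\|_*$ by \eqref{empty}. For large $\mu$ the second is $\sigma$-balanced, with $L^1$ norm at most $2m_k$. The third has $\|\cdot\|_*$ norm at most $3m_kn\epsilon_k\le3m_k\ell_k/K$. The jump at the end of $\mathcal I_k$ has the same form with the opposite sign, and with $y_k,g_k$ in place of $x_k,f_k$. Therefore
\[
\cE(\rho^1)\le4\sqrt d\,\mathfrak m/\sigma+6c/K+o(1)\qquad(\mu\to\infty).
\]

\begin{proof}[Proof of Proposition~\ref{prop1}]
Choose $\sigma$ so that $c\le E$ in \eqref{cost} and $4\sqrt d\,\mathfrak m/\sigma<\delta/3$. This fixes finitely many moves. Next choose $K$ with $6E/K<\delta/3$. In case (c), choose $L$ with $CL^{-\alpha}\sum_k\ell_k<\delta/2$. Finally take $\mu$ large, and apply Lemmas~\ref{lem-pert} and~\ref{lem-sob}.
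\end{proof}

\subsection{The critical case}

\begin{proof}[Proof of Proposition~\ref{prop2}]
Consider one jump, from $f$ to $g$, and divide its window into four intervals of length $\tau/2$. In the $i$th interval we pass from $f^{i-1}$ to $f^i$, where $f^i=f+\frac i4(g-f)$. Write $f^{i-1}=h+\bar f$ and $f^i=h+\bar g$, with
\[
h=\min\{f^{i-1},f^i\}\ge0,\qquad\bar f=\tfrac14(f-g)_+,\qquad\bar g=\tfrac14(g-f)_+.
\]
The functions $\bar f,\bar g$ have total mass at most $\beta/8$, and they have equal masses on each cube of $\cQ_\sigma$. Couple them by the normalized product measure on each such cube. Split this coupling over the finer grid $\cQ_{24\sigma}$, as in Section~\ref{sec-split}. We obtain $\bar f=\sum_{k=1}^Nf_k$ and $\bar g=\sum_{k=1}^Ng_k$. Here $f_k,g_k$ have mass $m_k$, and they are supported in fine cubes $Q_k,Q_k'$ that lie in a common coarse cube.

Choose interior points $x_k\in Q_k$ and $y_k\in Q_k'$, and put $\xi_k=y_k-x_k$, so that $|\xi_k|\le\sqrt d/\sigma$. An equality $x_j+\theta\xi_j=x_k+\theta\xi_k$ with $\theta\in[0,1]$ forces $x_j-x_k$ to lie on a segment determined by $\xi_j-\xi_k$. Segments are null sets, since $d\ge2$. So after slightly translating each pair $(x_k,y_k)$, we may assume that no such equality occurs for $j\ne k$.

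Fix $L$ with $L^\alpha\ge N^{1/d}$. Take $\epsilon$ so small that the balls $B(x_k+\theta\xi_k,2^L\epsilon)$ are disjoint for each $\theta\in[0,1]$, and that $B(x_k,\epsilon)\subset Q_k$ and $B(y_k,\epsilon)\subset Q_k'$. Let $U$ be the union of the former balls over all $k$ and $\theta$. Then $|U|\to0$ as $\epsilon\to0$. Define $h^U$ using the grid $\cQ_{24\sigma}$.

Divide the $i$th interval into thirds, and let $t',t''$ be the midpoints of the first and the last third. Let $\vartheta$ increase smoothly from $0$ to $1$, with $\dot\vartheta\le12/\tau$ and $\dot\vartheta$ compactly supported in the middle third. Put $\rho^1=f^{i-1}$ before $t'$ and $\rho^1=f^i$ after $t''$, with $\bu^1=0$. Between $t'$ and $t''$ put
\[
\rho^1=h^U+\sum_km_k\phi_\epsilon(x-x_k-\vartheta\xi_k),\qquad\bu^1=\dot\vartheta\sum_k\bW_{\xi_k,L}\Big(\frac{x-x_k-\vartheta\xi_k}\epsilon\Big).
\]
This pair solves the transport equation, and $\rho^1\ge0$. By Lemma~\ref{lem-W}, $|\bu^1|\lesssim(\sigma\tau)^{-1}$ and
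\[
\|\nabla\bu^1(t)\|_{L^d}\lesssim N^{1/d}L^{-\alpha}(\sigma\tau)^{-1}\le(\sigma\tau)^{-1}.
\]
For small $\epsilon$, the $L^1$ distance from $\rho^1(t)$, $t'\le t<t''$, to each of $f^{i-1}$ and $f^i$ is at most $2|U|\|h\|_{L^\infty}+\beta/4\le\beta/2$. This bounds the two new jumps and gives $\|\rho^1(t)-\rho(t)\|_{L^1}\le2\beta$. Both jumps are $24\sigma$-balanced. Their windows of half-length $\tau/12$ are the first and the last third.
\end{proof}

\section{Proof of Theorem~\ref{thm-crit}}

Put $f=1+|\rho|$ and $\omega=(Mf)^\alpha$, so that $1\le\omega\le1+(M\rho)^\alpha$. Sections~\ref{sec-traj}--\ref{sec-test} prove (i), working in $\R^d$. Section~\ref{sec-pos} proves (ii) and (iii).

\subsection{Choosing a trajectory}\label{sec-traj}

For $x\in\T^d$, let $z(t)$ be a continuous lift of $X_t(x)$, and put
\[
\lambda(t):=1+\Lambda(t)+F(t,z(t)).
\]
Since the flow preserves measure, $\lambda\in L^1(0,1)$ for a.e.\ $x$. For $0<\ell<\frac14$ define
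\[
G(t,\cdot):=F(t,\cdot)\one_{\{F(t)>\lambda(t)\}\cap B(z(t),\ell)},\qquad e(t):=\ell^{-1}I_\ell(\omega G)(z(t)),\qquad E_\ell:=\int_0^1e(t)\,dt.
\]
We will use that
\begin{equation}\label{Gfacts}
F\le\lambda+G\ \text{ on }B(z(t),\ell),\qquad\int_{\R^d}\omega G\,dy\le\ell^de(t).
\end{equation}

\begin{lemma}\label{lem-E}
There is a sequence $\ell\to0$ along which $E_\ell\to0$ for a.e.\ $x$.
\end{lemma}
\begin{proof}
The function $H=\omega F\one_{\{F>\Lambda\}}$ is integrable by assumption. Since $X_t$ preserves measure,
\[
\int_{\T^d}E_\ell\,dx\le\frac1\ell\int_{|h|<\ell}|h|^{1-d}\int_0^1\int_{\T^d}H(t,y)\one_{\{F(t,y)>1+F(t,y-h)\}}\,dy\,dt\,dh.
\]
The indicator tends to zero in measure as $h\to0$, because translations are continuous in $L^1$. So the right side tends to zero as $\ell\to0$, and a subsequence of $E_\ell$ converges to zero a.e.
\end{proof}

Let $t_1\in(0,1)$ be a Lebesgue point of $t\mapsto\rho(t)\in L^1(\T^d)$. For every constant $\rho_*$ and every compactly supported Lipschitz function $\varphi$ on $[0,t_1]\times\R^d$,
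\begin{equation}\label{identity}
\int(\rho(t_1)-\rho_*)\varphi(t_1)-\int(\rho_0-\rho_*)\varphi(0)=\int_0^{t_1}\!\!\int(\rho-\rho_*)(\partial_t\varphi+\bu\cdot\nabla\varphi).
\end{equation}
For smooth $\varphi$ this follows from the weak formulation. The general case follows by mollifying $\varphi$ and using dominated convergence, since $f$ and $f\bu$ are locally integrable.

We now fix $x$ such that $z$ is an integral curve, $\lambda\in L^1$, and Lemma~\ref{lem-E} holds. We also require that $x$ be a Lebesgue point of $\rho_0$, that $z(t_1)$ be one of $\rho(t_1)$, and that $z(t)$ be one of $\bu(t)$ for a.e.\ $t$. Almost every $x$ qualifies. It suffices to prove that $\rho(t_1,z(t_1))=\rho_0(x)$.

\subsection{Constructing an approximate field}

Let $\kappa\in(0,1)$. We fix a time $t$ and omit it from the notation. Write $B=\overline B(z,\ell/2)$. Define $\epsilon(y)>0$ by
\[
\int_{B(y,\epsilon(y))}f=|B(0,\kappa\ell)|.
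\]
Since $f\ge1$, this radius is unique, $1$-Lipschitz in $y$, and at most $\kappa\ell$. The definition gives $(\kappa\ell/\epsilon)^{d-1}\le\omega$. Together with \eqref{Gfacts} and \eqref{hedberg}, this implies
\begin{equation}\label{scale}
\int\epsilon^{1-d}G\,dy\le\kappa^{1-d}\ell e,\qquad I_{\epsilon(y)}f(y)\lesssim\kappa\ell\,\omega(y).
\end{equation}

Let $\Omega=\{MG>\lambda\}$, which is a bounded open set, and let $d_\Omega=\operatorname{dist}(\cdot,\R^d\setminus\Omega)$. Put
\[
\delta_0=\frac{\kappa\ell^{d+1}}{\lambda\int_Bf},\qquad\delta=\tfrac14\min\{\epsilon,\ \delta_0+d_\Omega\}.
\]
The radius $\delta$ is positive and $\frac14$-Lipschitz. For $y\in B$ define
\[
\bv(y):=\bu_{\delta(y)}(y),\qquad g(y):=2\fint_{B(y,\delta(y))}F,\qquad b(y):=\int\one_{\{|y-y'|<\epsilon(y')\}}\epsilon(y')^{-d}G(y')\,dy'.
\]
These functions are jointly measurable in $(t,y)$. The function $g$ is continuous in $y$, and $\lip\bv\le g$ by \eqref{avg}.

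\begin{lemma}\label{lem-v}
For a.e.\ $t$ and all $y\in B$,
\begin{align}
g(y)&\lesssim\lambda+b(y),\label{v1}\\
|\bv(y)-\dot z|&\lesssim\lambda(|y-z|+\kappa\ell)+\kappa^{1-d}\ell e,\label{v2}\\
\int_Bf|\bu-\bv|&\lesssim\kappa\ell^{d+1}(1+e).\label{v3}
\end{align}
\end{lemma}
\begin{proof}
Let $y\in B$. Then $B(y,\delta(y))\subset B(z,\ell)$, so $F\le\lambda+G$ on that ball. Moreover
\begin{equation}\label{comparable}
|y-y'|<\delta(y)\quad\Longrightarrow\quad\tfrac34\epsilon(y)\le\epsilon(y')\le\tfrac54\epsilon(y)\ \text{ and }\ |y-y'|<\epsilon(y').
\end{equation}
If $4\delta(y)=\epsilon(y)$, then \eqref{comparable} gives $\fint_{B(y,\delta(y))}G\lesssim b(y)$. Otherwise there is $y_0\notin\Omega$ with $|y-y_0|\le4\delta(y)$, and this average is at most $5^dMG(y_0)\le5^d\lambda$. This proves \eqref{v1}.

By \eqref{scale}, the integral of $b$ along any segment is at most $2\int\epsilon^{1-d}G\le2\kappa^{1-d}\ell e$. Hence $|\bv(y)-\bv(z)|\lesssim\lambda|y-z|+\kappa^{1-d}\ell e$. Also $\dot z=\bu(z)$, and \eqref{potential} gives
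\[
|\bv(z)-\bu(z)|\lesssim\lambda\kappa\ell+I_\ell G(z)\le\lambda\kappa\ell+\ell e.
\]
This proves \eqref{v2}.

If $d_\Omega(y)\le\delta_0$, then $\delta(y)\le\delta_0$. If $d_\Omega(y)>\delta_0$, then $B(y,\delta(y))\subset\Omega$. In both cases \eqref{potential} and \eqref{comparable} give, for a.e.\ $y\in B$,
\[
|\bu(y)-\bv(y)|\lesssim\lambda\delta_0+\int\one_{\{|y-y'|<\epsilon(y')\}}\frac{(G+\lambda\one_\Omega)(y')}{|y-y'|^{d-1}}\,dy'.
\]
Multiply by $f(y)$ and integrate over $B$. Fubini's theorem, \eqref{scale} and \eqref{weighted} yield
\[
\int_Bf|\bu-\bv|\lesssim\kappa\ell^{d+1}+\kappa\ell\int(G+\lambda\one_\Omega)\,\omega\lesssim\kappa\ell^{d+1}+\kappa\ell\int G\omega.
\]
Now \eqref{v3} follows from \eqref{Gfacts}.
\end{proof}

We need $\bv$ and $g$ to be bounded in time as well. Let $\mathcal N$ be the set of times at which $\max_B(|\bv|+g)>N$. Since this maximum is finite for a.e.\ $t$, we can choose $N$ so large that
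\begin{equation}\label{trunc}
\int_{\mathcal N}\Big(|\dot z|+\ell^{-d}\int_Bf|\bu|\Big)dt\le\kappa\ell.
\end{equation}
Redefine $\bv=0$ and $g=0$ for $t\in\mathcal N$. Extend $\bv(t)$ to $\R^d$ by composing it with the nearest point projection onto $B$. Then $\bv\in L^\infty_tW^{1,\infty}_x$, and \eqref{v1} holds at a.e.\ time. By \eqref{v3} and \eqref{trunc},
\begin{equation}\label{flux}
\int_0^1\int_Bf|\bu-\bv|\,dy\,dt\lesssim\kappa\ell^{d+1}(1+E_\ell).
\end{equation}

\subsection{Constructing the test function}\label{sec-test}

Let $Y_t$, $0\le t\le t_1$, be the flow of $\bv$ with $Y_{t_1}=\mathrm{id}$. Let $C_1$ be a dimensional constant valid in \eqref{v1} and \eqref{v2}, and put
\[
A:=\exp\Big(C_1\int_0^1\lambda\,dt\Big),\qquad R_0:=\frac\ell{8A}.
\]
The number $A$ does not depend on $\kappa$ or $\ell$. We take $\kappa$ small in terms of $A$. We then take $\ell$, along the sequence of Lemma~\ref{lem-E}, so small that $\kappa^{1-d}E_\ell\le\kappa$.

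Let $|y-z(t_1)|\le R_0$. Apply Gronwall's inequality backward from $t_1$, using \eqref{v2} outside $\mathcal N$ and \eqref{trunc} on $\mathcal N$. As long as $Y_t(y)$ remains in $B$, we get
\begin{equation}\label{confine}
|Y_t(y)-z(t)|\le A\big(R_0+C\kappa\ell(1+\log A)\big)\le\ell/4.
\end{equation}
By continuity, \eqref{confine} holds for all $t\in[0,t_1]$.

Define $h_t(y)=|Y_t^{-1}(y)-z(t_1)|$. For $0\le R\le R_0$, put
\[
S_t(R)=\{h_t=R\},\qquad\Gamma(t,R)=\max_{S_t(R)}g(t,\cdot),\qquad m(t,R)=\exp\Big(-\int_t^{t_1}\Gamma(\tau,R)\,d\tau\Big).
\]
The function $\Gamma$ is bounded, and it is continuous in $R$. Hence $m$ is continuous. Finally set
\[
\psi_t(R)=\int_{\min\{R,R_0\}}^{R_0}m(t,R')\,dR'\qquad(R\ge0).
\]

\begin{lemma}\label{lem-test}
For each $t\in[0,t_1]$, the functions $\psi_t\circ h_t$ and $\psi_0\circ h_t$ are $1$-Lipschitz. Moreover $\psi_0(0)\ge\ell/(16A^2)$.
\end{lemma}
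\begin{proof}
Let $y\in S_t(R)$ with $R\le R_0$. The trajectory of $\bv$ through $(t,y)$ lies on $S_\tau(R)$ at each time $\tau$. Apply Gronwall's inequality to its distance from a nearby trajectory, and let the latter converge to it. Since $\lip\bv\le g$, and $g$ is bounded and continuous in space, we obtain $\lip h_t(y)\le1/m(t,R)$. On the other hand, $\lip\psi_t(R)\le m(t,R)$ and $\lip\psi_0(R)\le m(0,R)\le m(t,R)$. Both compositions vanish where $h_t\ge R_0$. So both are Lipschitz functions with $\lip\le1$ everywhere, and the first claim follows.

Let $V(t)=\psi_t(0)$. Then $V(t_1)=R_0$ and $V'=\int_0^{R_0}m\Gamma\,dR$ a.e. By \eqref{v1} and the definition of $b$,
\[
V'\le C_1\lambda V+C_1\int\epsilon(y')^{-d}G(y')\int_{[0,R_0]\cap h_t(B(y',\epsilon(y')))}m(t,R)\,dR\,dy'.
\]
The image of the ball under $h_t$ is an interval. The inner integral is therefore the oscillation of $\psi_t\circ h_t$ on $B(y',\epsilon(y'))$, which is at most $2\epsilon(y')$. By \eqref{scale},
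\[
V'\le C_1\lambda V+2C_1\kappa^{1-d}\ell e.
\]
Hence $R_0\le A(V(0)+2C_1\kappa\ell)$. This gives the second claim for small $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-crit}(i)]
Let $\varphi(t,y)=\psi_0(h_t(y))$. This function is Lipschitz in $(t,y)$ and constant along the flow of $\bv$, so $\partial_t\varphi+\bv\cdot\nabla\varphi=0$ a.e. It satisfies $0\le\varphi\le\ell$ and $|\nabla\varphi|\le1$. By \eqref{confine}, $\varphi(t)$ is supported in $\overline B(z(t),\ell/4)$. Lemma~\ref{lem-test} gives $\varphi(t_1,z(t_1))\ge\ell/(16A^2)$, and hence $\int\varphi(t_1)\ge c_A\ell^{d+1}$, where $c_A>0$ depends only on $A$ and $d$.

Insert $\varphi$ in \eqref{identity} with $\rho_*=\rho_0(x)$. The right side equals $\iint(\rho-\rho_*)(\bu-\bv)\cdot\nabla\varphi$. By \eqref{flux}, its absolute value is at most $C(1+|\rho_*|)\kappa\ell^{d+1}$. By the choice of the Lebesgue points, the left side equals
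\[
\big(\rho(t_1,z(t_1))-\rho_*\big)\int\varphi(t_1)+o(\ell^{d+1}).
\]
Letting $\ell\to0$ gives $c_A|\rho(t_1,z(t_1))-\rho_*|\le C(1+|\rho_*|)\kappa$. Now let $\kappa\to0$.
\end{proof}

\subsection{Nonnegative solutions}\label{sec-pos}

Let $\rho\ge0$. We may assume $\rho_0\not\equiv0$, since mass is conserved. We use Ambrosio's superposition principle \cite[Section 3]{AC14}. It gives a finite measure $\eta\ge0$ on the absolutely continuous integral curves $\gamma$ of $\bu$, such that $\gamma(0)$ has law $\rho_0\,dx$ and $\gamma(t)$ has law $\rho(t)\,dx$ for a.e.\ $t$. Write
\[
\bar\gamma(t)=X_t(\gamma(0)),\qquad D_t=\operatorname{dist}(\gamma(t),\bar\gamma(t)).
\]
It suffices to prove that $D\equiv0$ for $\eta$-a.e.\ curve. We may do this after restricting $\eta$ to $\{\rho_0(\gamma(0))\le k\}$, with $k$ arbitrary. Then the law of $\gamma(t)$ is at most $\rho(t)\,dx$, and the law of $\bar\gamma(t)$ is at most $k\,dx$. From now on, constants may depend on $k$ and $\|\rho_0\|_{L^1}$.

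Let $0<\delta<\frac1{10}$ and $Z_t=\{\delta\le D_t<2\delta\}$. Since $D_0=0$ and $|\dot D_t|\le|\bu(t,\gamma)-\bu(t,\bar\gamma)|$,
\[
\eta\Big(\sup_tD_t\ge2\delta\Big)\le\Phi(\delta):=\frac1\delta\int_0^1\int_{Z_t}|\bu(t,\gamma(t))-\bu(t,\bar\gamma(t))|\,d\eta\,dt.
\]
So it is enough to show that $\liminf_{\delta\to0}\Phi(\delta)=0$.

Let $m_\delta(t)=\eta(Z_t)$, which tends to zero as $\delta\to0$ for each $t$. Let $\mu$ be the sum of the densities of the laws of $\gamma(t)$ and $\bar\gamma(t)$ under $\eta|_{Z_t}$. Then $\mu\le\rho+k$, and $\mu$ has mass $2m_\delta$. On $Z_t$ the two points are within distance $2\delta$ of each other, so
\begin{equation}\label{localmass}
\int_{B(y,3\delta)}\mu\lesssim\delta^d\qquad\text{for every }y.
\end{equation}
H\"older's inequality and \eqref{localmass} give, for any function $g$ on $\T^d$,
\begin{equation}\label{localholder}
\frac1\delta\int\|g\|_{L^d(B(y,3\delta))}\,\mu(y)\,dy\lesssim m_\delta^\alpha\|g\|_{L^d}.
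\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-crit}(ii)]
Put $K_\delta=\delta^{-1}I_{3\delta}\mu$. By \eqref{potential} and Fubini's theorem,
\[
\Phi(\delta)\lesssim\int_0^1\int FK_\delta\,dy\,dt=\int_0^1\int_0^\infty\int_{\{F(t)>a\}}K_\delta\,dy\,da\,dt.
\]
By \eqref{hedberg} and \eqref{localmass}, $K_\delta\lesssim\omega$. For any set $S$ we have $I_{3\delta}\one_S(y)\lesssim|S\cap B(y,3\delta)|^{1/d}$, so \eqref{localholder} gives
\[
\int_SK_\delta\lesssim m_\delta^\alpha|S|^{1/d}.
\]
Thus the innermost integral tends to zero for a.e.\ $(t,a)$. It is bounded by $C|\{F(t)>a\}|^{1/d}$ for $a\le\Lambda(t)$, and by $C\int_{\{F(t)>a\}}\omega$ for $a>\Lambda(t)$. This majorant is integrable in $(t,a)$ by assumption. Hence $\Phi(\delta)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-crit}(iii)]
On $Z_t$, \eqref{potential} and \eqref{hedberg} give
\[
|\bu(\gamma)-\bu(\bar\gamma)|\le|\bu-\bu_\delta|(\gamma)+C\delta MF(\bar\gamma).
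\]
We have $MF\in L^1_{t,x}$, and $\bar\gamma(t)$ has bounded density. So the second term contributes $o(1)$ to $\Phi(\delta)$, by dominated convergence.

To treat the first term, fix $t$ and put $P=\max\{p',d\}<\infty$. Define
\[
\varrho=\|\rho(t)\|_{L^p}^{-p'/d},\qquad a=\min\{\delta,\delta^{2P/d}\varrho\},\qquad b=\min\{\delta,\delta^{-2P/d}\varrho\}.
\]
We split $\bu-\bu_\delta=(\bu-\bu_a)+(\bu_a-\bu_b)+(\bu_b-\bu_\delta)$.

Interpolation between $L^1$ and $L^p$ gives $\|\rho\|_{L^{P'}}\lesssim\varrho^{-d/P}$. Young's inequality and \eqref{potential} give $\|\bu-\bu_a\|_{L^P}\lesssim a^{d/P}\|F\|_{L^d}$. Therefore
\[
\int\rho|\bu-\bu_a|\lesssim\delta^2\|F\|_{L^d}.
\]
Next, $\log(b/a)\lesssim|\log\delta|$. So \eqref{twoscale} and H\"older's inequality give $|\bu_a-\bu_b|(y)\lesssim|\log\delta|^\alpha\|F\|_{L^d(B(y,\delta))}$. By \eqref{localholder},
\[
\frac1\delta\int|\bu_a-\bu_b|\,\mu\lesssim(|\log\delta|\,m_\delta)^\alpha\|F\|_{L^d}.
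\]
Finally, either $b=\delta$, or $b=\delta^{-2P/d}\varrho<\delta$ and
\[
\|\bu_b-\bu_\delta\|_{L^\infty}\lesssim b^{-d/p'}\|\bu\|_{L^{p'}}\le\delta^2\|\rho\|_{L^p}\|\bu\|_{L^{p'}}.
\]
The functions $\|F\|_{L^d}$ and $\|\rho\|_{L^p}\|\bu\|_{L^{p'}}$ are integrable in time. Hence
\[
\Phi(2^{-j})\le o(1)+C\int_0^1\big(j\,m_{2^{-j}}(t)\big)^\alpha\|F(t)\|_{L^d}\,dt\qquad(j\to\infty).
\]
The sets $Z_t$ for different $j$ are disjoint. Averaging over $N\le j<2N$ and using the concavity of $x\mapsto x^\alpha$, we get
\[
\frac1N\sum_{j=N}^{2N-1}\Phi(2^{-j})\le o(1)+C\int_0^1\eta\big(0<D_t<2^{1-N}\big)^\alpha\|F(t)\|_{L^d}\,dt.
\]
The right side tends to zero as $N\to\infty$, by dominated convergence. Thus $\liminf_{\delta\to0}\Phi(\delta)=0$.
\end{proof}

\end{document}
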